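\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newcommand{\kn}[1]{{\left\vert\kern-0.25ex\left\vert\kern-0.25ex\left\vert #1
\right\vert\kern-0.25ex\right\vert\kern-0.25ex\right\vert}}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Kakeya-Nikodym spaces and NLS on spheres]{Multilinear Kakeya-Nikodym estimates and nonlinear Schr\"odinger equations on spheres below the Sobolev thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

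\begin{abstract}
We show that multiplication of spherical harmonics on $\Sp^2$ loses no power of the frequency in a microlocal Kakeya-Nikodym norm. It follows that the cubic Schr\"odinger equation on $\Sp^2$ is locally well posed, with an analytic flow, in the associated spaces of every regularity $s>0$. In Sobolev spaces this is impossible for $s<1/4$. For every other odd power and dimension $d\ge2$ we obtain well-posedness strictly below the scaling exponent. For the cubic equation the range is $s>(d-2)/4$, which is optimal up to the endpoint. The theory is deterministic, and it applies almost surely to random data.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sp^d\subset\R^{d+1}$, $d\ge2$, be the round sphere with its probability measure. We write $E_n$ for the space of spherical harmonics of degree $n$, $\pi_n$ for the orthogonal projection onto it, and $\ld_n=n+1$. When $d=2$, Burq, G\'erard and Tzvetkov \cite{BGT} proved that
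\begin{equation}\label{eq:BGT}
\|e\,e'\|_{L^2}\le C\min(\ld_n,\ld_{n'})^{1/4}\|e\|_{L^2}\|e'\|_{L^2},\qquad e\in E_n,\ e'\in E_{n'}.
\end{equation}
Multilinear and higher-dimensional versions are in \cite{BGT2,GZZ}. Such estimates are the basis of the Cauchy theory for
\begin{equation}\label{eq:NLS}
i\partial_tu+\Delta u=\pm|u|^{2m}u,\qquad u(0)=f,\qquad m=1,2,\dots,
\end{equation}
whose scaling exponent is $s_c=\frac d2-\frac1m$.

For the cubic equation on $\Sp^2$ one has $s_c=0$, but \eqref{eq:BGT} gives well-posedness in $H^s$ only for $s>1/4$ \cite{BGT}. Takaoka \cite{Tak} reached $s=1/4$ in a modulation space. For $0\le s<1/4$ the flow is not uniformly continuous on bounded subsets of $H^s$, because of harmonics concentrating on a great circle \cite{BGT0,Ban}. In all other cases \eqref{eq:NLS} is well posed in $H^s$ for $s>s_c$ \cite{BGT2,Yang}. Below $s_c$, concentration at a point leads to norm inflation; see \cite{CCT} for $\R^d$ and \cite{QSZZ} for $\Sp^2$.

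On $\Sp^2$ the cubic equation has been solved at every positive regularity for two kinds of data. One is zonal data \cite{EHM}. The other is Gaussian random data, treated by Burq, Camps, Sun and Tzvetkov \cite{BCST}. There the nonlinear Picard iterate gains no regularity \cite{BCLST}, and their proof uses a quasilinear scheme with random averaging operators. They observe that the deterministic approach through Fourier-Lebesgue spaces seems to fail on the sphere, one obstruction being that the $\pi_n$ are not uniformly bounded on $L^q$ for $q\ne2$ \cite[Remark 1.2]{BCST}. They also ask about more general randomizations.

\medskip

Our starting point is the theorem of Miao, Sogge, Xi and Yang \cite{MSXY}, which follows work of Sogge \cite{Sog} and Blair and Sogge \cite{BS}. It says that the factor $\ld^{1/4}$ in \eqref{eq:BGT} drops to $\ld^\eps$ if one eigenfunction is measured by its largest average over geodesic tubes. To iterate an estimate of this type in a nonlinear equation, one must also control the concentration of the \emph{product}. We do so by using tubes in phase space.

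Let $\mathcal V$ be the set of vectors $\zeta=p+iq$ with $p,q\in\R^{d+1}$ orthonormal, equipped with its invariant probability measure. The Gaussian beam along the great circle determined by $(p,q)$ is
\[
b_{n,\zeta}(x)=c_n\,(x\cdot\zeta)^n\in E_n,\qquad c_n>0,\quad\|b_{n,\zeta}\|_{L^2}=1 .
\]
With $D_n=\dim E_n\approx\ld_n^{d-1}$, we define
\begin{equation}\label{eq:norm}
\kn e=D_n^{1/2}\sup_{\zeta\in\mathcal V}|\la e,b_{n,\zeta}\ra|\quad(e\in E_n),
\qquad
\|f\|_{KN^s}^2=\sum_{n\ge0}\ld_n^{2s}\kn{\pi_nf}^2 .
\end{equation}
One may regard $|\la e,b_{n,\zeta}\ra|^2$ as the mass of $e$ in a microlocal tube of width $\ld_n^{-1/2}$, and $1/D_n$ as the volume of that tube. Thus $\kn e^2$ is a maximal average. We have $H^{s+(d-1)/2}\subset KN^s\subset H^s$, and $KN^s$ is not contained in $H^{s+\eps}$ for any $\eps>0$ (see \S3). Put
\begin{equation}\label{eq:exponents}
\kappa=\frac{d-1}4-\frac1{4m},\qquad s_*=s_c-\kappa=\frac{d+1}4-\frac3{4m}.
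\end{equation}
The following is our main result. The spaces $X^{s,b}_T$ are defined in \S4.

\begin{theorem}\label{thm:main}
Let $d\ge2$, $m\ge1$ and $s>s_*$. There is $b>1/2$ with the following property. For every $R>0$ there is $T>0$ such that, if $\|f\|_{KN^s}<R$, then \eqref{eq:NLS} has a unique solution
\[
u\in X^{s,b}_T\subset C([-T,T];KN^s)\cap L^{2m+2}([-T,T]\times\Sp^d).
\]
The map $f\mapsto u$ is Lipschitz and real analytic on this ball. If also $f\in KN^\sigma$ with $\sigma>s$, then $u\in C([-T,T];KN^\sigma)$. In particular smooth data give smooth solutions on $[-T,T]$.

If $m=1$ and $s<s_*$, then for no $t\neq0$ is the map $f\mapsto u(t)$ of class $C^3$ at the origin of $KN^s$.
\end{theorem}

For the cubic equation on $\Sp^2$ we have $s_*=0$, so the theorem covers the whole range above scaling. In every other case $\kappa>0$, and it goes strictly below scaling. For the cubic equation $s_*=s_c/2$. For the energy-critical equations on $\Sp^3$ and $\Sp^4$ we get $s_*=5/8$ and $s_*=1/2$ respectively, and on $\Sp^3$ we have $s_*<1$ for every power.

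The theorem rests on an eigenfunction estimate with the same norm on both sides.

\begin{theorem}\label{thm:multi}
Let $k\ge3$, let $n_1,\dots,n_k\ge0$, and let $N_1\ge\dots\ge N_k$ be the decreasing rearrangement of $\ld_{n_1},\dots,\ld_{n_k}$. If $e_j\in E_{n_j}$ for $j<k$, then
\begin{equation}\label{eq:multi}
\kn{\pi_{n_k}(e_1\cdots e_{k-1})}\le C_{d,k}\,N_3^{-\frac12}\,(N_3\cdots N_k)^{\frac{d-1}4}\prod_{j<k}\kn{e_j}.
\end{equation}
In particular, on $\Sp^2$, uniformly in all four degrees,
\[
\kn{\pi_n(e_1\overline{e_2}e_3)}\le C\kn{e_1}\,\kn{e_2}\,\kn{e_3}.
\]
\end{theorem}

For random data it remains only to check that the initial norm is finite.

\begin{corollary}\label{cor:random}
Let $s'>s>s_*$, and let $f=\sum_nf_n$ be of one of the following forms.
\begin{enumerate}
\item[(a)] $f_n=U_n\pi_ng$, where $g\in H^{s'}$ is arbitrary and $U_n$ is Haar distributed on the unitary group of $E_n$.
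\item[(b)] $f_n=\sum_ja_{n,j}X_{n,j}e_{n,j}$, where $(e_{n,j})_j$ is any orthonormal basis of $E_n$, the $X_{n,j}$ are independent and centered with $\sup_{n,j}\mathbb E|X_{n,j}|^p<\infty$ for all $p$, and $\sum_n\ld_n^{2s'}D_n\max_j|a_{n,j}|^2<\infty$.
\end{enumerate}
Then almost surely $f\in KN^s$. Hence the smooth solutions with data $\sum_{n\le N}f_n$ exist on a common interval $[-T,T]$ and converge in $C([-T,T];KN^s)$ to a solution of \eqref{eq:NLS}.
\end{corollary}

With $d=2$, $m=1$ and Gaussian coefficients, case (b) gives \cite[Theorem 1.1]{BCST}. Theorem \ref{thm:main} adds that those solutions belong to a deterministic local flow on a Banach space and depend analytically on the data. Randomizations as in (a) and (b) were studied by Burq and Lebeau \cite{BL}.

The norm \eqref{eq:norm} is a coherent state norm in the spirit of Feichtinger and Gr\"ochenig \cite{FG}, and it plays the part that Fourier-Lebesgue norms play in flat problems such as \cite{GH}. Our passage from Theorem \ref{thm:multi} to Theorem \ref{thm:main} adapts the method of Bourgain \cite{Bou} and the lattice point count of \cite{BGT}. The main new ingredient is an $L^1$ bound for the integral of a product of beams, regarded as a function of their geodesics.

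The plan is as follows. Section 2 gives an example which proves the last assertion of Theorem \ref{thm:main}. Section 3 collects properties of the norm, deduces Corollary \ref{cor:random}, and reduces Theorem \ref{thm:multi} to the $L^1$ bound. In Section 4 we prove well-posedness assuming Theorem \ref{thm:multi}. The $L^1$ bound is proved in Section 5.

\section{A focusing example}

We show that \eqref{eq:multi} is sharp, up to $n^\eps$, for four equal degrees. For $d\ge3$ the example focuses at about $\sqrt n$ points of one great circle.

\begin{proposition}\label{prop:example}
For $\eps>0$ and all large $n$ there is $e\in E_n$ with
\[
\kn e\le1,\qquad \kn{\pi_n(|e|^2e)}\ge n^{\frac{d-2}2-\eps}.
\]
\end{proposition}

\begin{proof}
If $d=2$, Lemma \ref{lem:random} below provides $e$ with $\kn e=1$ and $\|e\|_2\ge n^{-\eps/3}$. By \eqref{eq:compare},
\[
\kn{\pi_n(|e|^2e)}\ge\|\pi_n(|e|^2e)\|_2\ge\|e\|_4^4/\|e\|_2\ge\|e\|_2^3 .
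\]

Let $d\ge3$. Let $P_y\in E_n$ be the zonal harmonic with pole $y$ and $P_y(y)=1$, so that $\la g,P_y\ra=g(y)/D_n$ for $g\in E_n$. We use the classical bound
$|P_y(x)|\lesssim(1+n\operatorname{dist}(x,\pm y))^{-(d-1)/2}$ \cite{Sze}. We also use the fact that $\|g\|^2_{L^2(B)}\lesssim r\|g\|_2^2$ for $g\in E_n$ and any ball $B$ of radius $r\ge1/n$ \cite{Sog2}. Summing over dyadic shells gives
\begin{equation}\label{eq:shell}
\int|g\,g'P_y|\lesssim n^{-1}\log n\,\|g\|_2\|g'\|_2,\qquad g,g'\in E_n.
\end{equation}

Let $\gamma(\theta)=(\cos\theta,\sin\theta,0,\dots,0)$, $b(x)=c_n(x_1+ix_2)^n$ and $\delta=(\log n)^{-6}$. Let $Q$ be the orthogonal projection onto angular frequencies $|\ell|\le(1-\delta)n$ in the $(x_1,x_2)$-plane. It is an average of rotations against a Dirichlet kernel of mass $O(\log n)$. For $y\in\gamma$ put $w_y=QP_y$, a real function. Then \eqref{eq:shell} holds for $w_y$ with an extra factor $\log n$.

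The Fourier coefficients of $\theta\mapsto P_{\gamma(0)}(\gamma(\theta))$ have sum $1$ and are proportional to
$\frac{(\nu)_j(\nu)_{n-j}}{j!(n-j)!}$, $0\le j\le n$, where $\nu=\frac{d-1}2\ge1$ and the frequency is $n-2j$ \cite{Sze}. So each is $O(1/n)$, and
\[
\|P_y-w_y\|_2^2=D_n^{-1}(P_y-w_y)(y)\lesssim\delta/D_n .
\]
Hence $\int|P_y^3-w_y^3|\lesssim\delta^{1/2}n^{-d}\log^2n=o(n^{-d})$. On the other hand $\int P_y^3\bar b=\bar b(y)\int P_y^4$, because $\pi_n(P_y^3)$ is zonal. By Bernstein's inequality $\int P_y^4\gtrsim n^{-d}$. Since $|b|\le c_n=|b(y)|$, we conclude that
\begin{equation}\label{eq:onefocus}
\Bigl|\int w_y^3\,\bar b\Bigr|\gtrsim c_nn^{-d},\qquad y\in\gamma.
\end{equation}

Take $M=\lceil\sqrt n\,\rceil$ equally spaced points $y_j=\gamma(\theta_j)$ and put $w_j=w_{y_j}$. We claim that
\begin{equation}\label{eq:flat}
\kn{\textstyle\sum_ja_jw_j}\lesssim c_nD_n^{-1/2}\delta^{-1/2}\log n\qquad\text{if }|a_j|\le1 .
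\end{equation}
Fix $\zeta$ and write $\varphi(\theta)=(\gamma(\theta)\cdot\zeta)^n=(Ae^{i\theta}+Be^{-i\theta})^n$, where $|A|+|B|\le1$. As $|\la w_j,b_{n,\zeta}\ra|=c_nD_n^{-1}|Q\varphi(\theta_j)|$, we need $\sum_j|Q\varphi(\theta_j)|\lesssim\delta^{-1/2}\log n$. We may assume $\varphi\ne0$ and $t=|B|/(|A|+|B|)\le1/2$.

If $t\ge\delta/4$, then $|\varphi(\theta)|\le\exp(-c\delta n\sin^2(\theta-\theta_*))$ for some $\theta_*$. So $\sum_j|\varphi(\theta_j-\theta)|\lesssim\delta^{-1/2}$ for every $\theta$, and we integrate against the Dirichlet kernel. If $t<\delta/4$, then $|Q\varphi|$ is at most the probability that a binomial variable with parameters $(n,t)$ is at least $\delta n/2$. This is $O(1/(\delta n))$ by Chebyshev's inequality. Thus \eqref{eq:flat} holds.

Now let $\epsilon_j,\epsilon_j'$ be independent random signs, let $|\eta_j|=1$, and set
\[
e_1=\sum\epsilon_jw_j,\qquad e_2=\sum\epsilon_j\epsilon_j'\eta_jw_j,\qquad e_3=\sum\epsilon'_jw_j .
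\]
The expectation of $\int e_1\bar e_2e_3\bar b$ is $\sum\bar\eta_j\int w_j^3\bar b$. By \eqref{eq:onefocus} there is a choice with $\kn{\pi_n(e_1\bar e_2e_3)}\gtrsim D_n^{1/2}Mc_nn^{-d}$. Since $c_n\approx n^{(d-1)/4}$, \eqref{eq:flat} yields
\[
\frac{\kn{\pi_n(e_1\bar e_2e_3)}}{\kn{e_1}\kn{e_2}\kn{e_3}}\gtrsim\frac{D_n^2M}{c_n^2\,n^{d}(\log n)^{12}}\approx\frac{n^{(d-2)/2}}{(\log n)^{12}} .
\]
Normalize so that $\kn{e_j}=1/3$, and put $e=\sum\omega_je_j$ with $|\omega_j|=1$. The coefficient of $\omega_1\bar\omega_2\omega_3$ in $|e|^2e$ is $2e_1\bar e_2e_3$, so some choice of the $\omega_j$ gives the required $e$.
\end{proof}

For $m=1$ and data $a\ld_n^{-s}e$ with $a$ real, the coefficient of $a^3$ in $\pi_nu(t)$ is $\mp it\ld_n^{-3s}e^{it\Delta}\pi_n(|e|^2e)$. Its $KN^s$ norm is $\gtrsim|t|\,n^{\frac{d-2}2-2s-\eps}$. If $s<\frac{d-2}4$ and $\eps$ is small, this is unbounded in $n$, while $\|\ld_n^{-s}e\|_{KN^s}\le1$. This proves the last assertion of Theorem \ref{thm:main}.

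\section{Kakeya-Nikodym averages in phase space}

\subsection{Elementary properties}
Let $h(x,\zeta)$ be the Euclidean distance from $x\in\Sp^d$ to the plane spanned by $p$ and $q$, so that $|x\cdot\zeta|^2=1-h^2$. If one of $x,\zeta$ is fixed and the other is uniformly distributed, then
\begin{equation}\label{eq:hlaw}
\mathbb P(h\le r)=r^{d-1},\qquad0\le r\le1 .
\end{equation}
It follows that $c_n\approx\ld_n^{(d-1)/4}$ and
\begin{equation}\label{eq:beam}
|b_{n,\zeta}(x)|\lesssim\ld_n^{\frac{d-1}4}e^{-\ld_nh(x,\zeta)^2/2}.
\end{equation}
Since $E_n$ is an irreducible representation of the rotation group, Schur's lemma gives
\begin{equation}\label{eq:resolution}
e=D_n\int_{\mathcal V}\la e,b_{n,\zeta}\ra\,b_{n,\zeta}\,d\zeta,\qquad e\in E_n.
\end{equation}
In particular
\begin{equation}\label{eq:compare}
\|e\|_2\le\kn e\le D_n^{1/2}\|e\|_2 .
\end{equation}
So $KN^s$ is a Banach space between $H^{s+(d-1)/2}$ and $H^s$. Finite sums of harmonics are dense in it. Both $e^{it\Delta}$ and complex conjugation act on it isometrically, the latter because $\overline{b_{n,\zeta}}=b_{n,\bar\zeta}$.

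\subsection{Random harmonics}
For typical harmonics the first inequality in \eqref{eq:compare} is nearly an equality.

\begin{lemma}\label{lem:random}
Let $f_n$ be as in Corollary \ref{cor:random}. Put $A_n=\|\pi_ng\|_2$ in case {\rm(a)} and $A_n=D_n^{1/2}\max_j|a_{n,j}|$ in case {\rm(b)}. Then $\mathbb E\kn{f_n}^2\le C_\eps\ld_n^\eps A_n^2$ for every $\eps>0$.
\end{lemma}

\begin{proof}
Let $F(\zeta)=D_n^{1/2}\la f_n,b_{n,\zeta}\ra$. For $p\ge2$ we have $\mathbb E|F(\zeta)|^p\le C_pA_n^p$. In case (a) this is the moment bound for a coordinate of a random unit vector. In case (b) it is the Marcinkiewicz-Zygmund inequality.

Since $|b_{n,\zeta}-b_{n,\zeta'}|\le nc_n|\zeta-\zeta'|$, \eqref{eq:compare} shows that $F$ has Lipschitz constant at most $nc_nD_n^{1/2}\sup|F|$. So $|F|\ge\frac12\sup|F|$ on a set of measure $\gtrsim\ld_n^{-C}$, with $C=C(d)$. Therefore $\mathbb E\sup|F|^p\le C'_p\ld_n^CA_n^p$, and we take $p$ large.
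\end{proof}

The lemma shows that $KN^s\not\subset H^{s+\eps}$. It also gives $\mathbb E\|f\|_{KN^s}^2<\infty$ in Corollary \ref{cor:random}, which therefore follows from Theorem \ref{thm:main}.

\subsection{Reduction to products of beams}
For fixed degrees $n_1,\dots,n_k$ set
\[
K(\zeta_1,\dots,\zeta_k)=\int_{\Sp^d}\prod_{j=1}^kb_{n_j,\zeta_j}(x)\,dx .
\]
A harmonic is orthogonal to all polynomials of lower degree. So $K$, and the left side of \eqref{eq:multi}, vanish unless
\begin{equation}\label{eq:polygon}
n_i\le\sum_{j\ne i}n_j\qquad\text{for every }i .
\end{equation}
The next proposition will be proved in \S5.

\begin{proposition}\label{prop:kernel}
In the notation of Theorem \ref{thm:multi},
\[
\prod_{j=1}^kD_{n_j}^{1/2}\int_{\mathcal V^k}|K|\,d\zeta_1\cdots d\zeta_k\le C_{d,k}\,N_3^{-\frac12}(N_3\cdots N_k)^{\frac{d-1}4}.
\]
\end{proposition}

It implies Theorem \ref{thm:multi}. Indeed, expanding each $e_j$ by \eqref{eq:resolution}, we get
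\[
\kn{\pi_{n_k}(e_1\cdots e_{k-1})}\le\prod_{j<k}\kn{e_j}\ \prod_{j\le k}D_{n_j}^{1/2}\ \sup_{\zeta_k}\int|K|\,d\zeta_1\cdots d\zeta_{k-1}.
\]
By rotation invariance the last integral does not depend on $\zeta_k$, so it equals $\int_{\mathcal V^k}|K|$.

\section{Proof of the main theorem I: the Cauchy problem}

Let $\mu_n=n(n+d-1)$ be the eigenvalue of $-\Delta$ on $E_n$. For a scalar function $a(n,\tau)$ and a set $J$ of degrees, write
\[
\|a\|_b^2=\sum_n\int_\R\la\tau+\mu_n\ra^{2b}|a(n,\tau)|^2d\tau,\qquad
a^J(t)=\sum_{n\in J}\int_\R a(n,\tau)e^{it\tau}d\tau .
\]
If $\hat u_n(\tau)\in E_n$ denotes the Fourier transform in time of $\pi_nu$, we set
\[
\|u\|_{X^{s,b}}=\bigl\|\ld_n^s\kn{\hat u_n(\tau)}\bigr\|_b .
\]
The space $X^{s,b}_T$ consists of the restrictions to $|t|\le T$, with the quotient norm. For $b>1/2$, Cauchy-Schwarz and dominated convergence give $X^{s,b}\subset C(\R;KN^s)$.

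Fix $\chi\in C_0^\infty(\R)$ equal to $1$ on $[-1,1]$. Then $\|\chi(t)e^{it\Delta}f\|_{X^{s,b}}=C\|f\|_{KN^s}$. As $\kn\cdot$ is not a Hilbert norm, we check that the usual Duhamel estimate survives.

\begin{lemma}\label{lem:duhamel}
If $0<b'<\frac12<b<1-b'$ and $0<T\le1$, then
\[
\Bigl\|\chi(t/T)\int_0^te^{i(t-t')\Delta}F(t')\,dt'\Bigr\|_{X^{s,b}}\le CT^{1-b-b'}\|F\|_{X^{s,-b'}} .
\]
\end{lemma}

\begin{proof}
After conjugation by $e^{it\Delta}$, the operator acts on Fourier transforms in time through the scalar kernel
\[
G(\tau,\tau')=\frac{T\bigl(\hat\chi(T(\tau-\tau'))-\hat\chi(T\tau)\bigr)}{2\pi i\tau'} .
\]
So it suffices to bound on $L^2(\R)$ the operator with kernel $\la\tau\ra^b|G|\la\tau'\ra^{b'}$. We have
\[
|G|\lesssim T^2\la T\tau\ra^{-3}\mathbf 1_{|\tau'|\le1/T}+T|\tau'|^{-1}\bigl(\la T\tau\ra^{-3}+\la T(\tau-\tau')\ra^{-3}\bigr)\mathbf 1_{|\tau'|>1/T}.
\]
The first two terms give operators of rank one and norm $O(T^{1-b-b'})$. For the third we use $\la\tau\ra\lesssim|\tau'|\la T(\tau-\tau')\ra$, the bound $|\tau'|^{b+b'-1}\le T^{1-b-b'}$, and Young's inequality.
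\end{proof}

Oscillation in time enters only through the following scalar estimate.

\begin{lemma}\label{lem:count}
For every $\eps>0$ there is $b'\in(\frac14,\frac12)$ with the following property. If $L\ge1$, $J$ is an interval of length $O(L)$, and $J'=[0,2L]$, then
\[
\|a^J\tilde a^{J'}\|_{L^2(\R)}\le C_\eps L^\eps\|\mathbf 1_Ja\|_{b'}\|\tilde a\|_{b'} .
\]
\end{lemma}

\begin{proof}
By Plancherel and Cauchy-Schwarz, the square of the best constant is
\[
\lesssim\sup_\tau\sum_{J\times J'}\int\frac{d\tau'}{\la\tau'+\mu_n\ra^{2b'}\la\tau-\tau'+\mu_{n'}\ra^{2b'}}
\lesssim\sup_\tau\sum_{J\times J'}\la\tau+\mu_n+\mu_{n'}\ra^{1-4b'} .
\]
On $J\times J'$ the integer $\mu_n+\mu_{n'}$ takes each value $O_\eps(L^\eps)$ times. Indeed, if $\min J\ge CL^2$ with $C$ large, the gaps between the $\mu_n$ exceed every $\mu_{n'}$, so the value determines $(n,n')$. Otherwise we are counting representations of an integer of size $O(L^4)$ as $(2n+d-1)^2+(2n'+d-1)^2$, and the divisor bound applies. The sum has $O(L^2)$ terms, so it is $O(L^{\eps+2(2-4b')})$. Now take $b'$ close to $\frac12$.
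\end{proof}

\begin{proposition}\label{prop:nonlinear}
Let $s>s_*$. There is $b'\in(\frac14,\frac12)$ such that for all $b>\frac12$ and $\sigma\ge s$,
\[
\|u_1\bar u_2u_3\cdots\bar u_{2m}u_{2m+1}\|_{X^{\sigma,-b'}}\le C\sum_i\|u_i\|_{X^{\sigma,b}}\prod_{j\ne i}\|u_j\|_{X^{s,b}} .
\]
\end{proposition}

\begin{proof}
We may first assume that each $u_j$ involves finitely many degrees. Let $n_0$ be the degree of the output, $n_j$ the degree taken from $u_j$, and $\nu_j=\ld_{n_j}$. The position of the conjugates will not matter. So it suffices to treat the terms with
\[
\nu_1\ge\nu_2\ge\dots\ge\nu_{2m+1},\qquad L\le\nu_2<2L,
\]
and to sum over dyadic $L\ge1$. By \eqref{eq:polygon} we have $\nu_0\lesssim\nu_1$ and $|n_0-n_1|\le4mL$.

Apply Theorem \ref{thm:multi} with $k=2m+2$. Since $\kappa\ge0$, the constant $W$ in \eqref{eq:multi} satisfies
\[
W\lesssim(N_3\cdots N_k)^\kappa\le\prod_{j\ge2}\nu_j^\kappa .
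\]
The ordering also gives $\prod_{j\ge4}\nu_j^{1/2}\le\prod_{j\ge2}\nu_j^{(m-1)/(2m)}$. As $s_*=\kappa+\frac{m-1}{2m}$, we obtain
\begin{equation}\label{eq:weights}
\nu_0^\sigma W\lesssim L^{s_*-s}\,\nu_1^\sigma\prod_{j\ge2}\nu_j^s\prod_{j\ge4}\nu_j^{-1/2}.
\end{equation}

Let $a_j(n,\tau)=\ld_n^{\sigma_j}\kn{\hat u_{j,n}(\tau)}$, where $\sigma_1=\sigma$, $\sigma_2=\sigma_3=s$, and $\sigma_j=s-\frac12$ for $j\ge4$. We estimate the scalar norm $\|\cdot\|_{-b'}$ of the output by pairing with $a_0\ge0$, where $\|a_0\|_{b'}=1$. Split the degrees into intervals $J$ of length $L$. Let $\tilde J$ be the $4mL$-neighborhood of $J$, and let $J'=[0,2L]$. After we apply Minkowski's inequality, \eqref{eq:multi} and \eqref{eq:weights}, all summands are nonnegative, and we may enlarge the range of summation. Plancherel's theorem then bounds the pairing by
\[
CL^{s_*-s}\sum_J\|a_0^{\tilde J}a_2^{J'}\|_{L^2}\|a_1^Ja_3^{J'}\|_{L^2}\prod_{j\ge4}\|a_j^{J'}\|_{L^\infty}.
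\]
For $j\ge4$, Cauchy-Schwarz gives $\|a_j^{J'}\|_\infty\lesssim L^\eps\|u_j\|_{X^{s,b}}$. The intervals $\tilde J$ have bounded overlap. So Lemma \ref{lem:count} and Cauchy-Schwarz in $J$ give the bound
\[
CL^{s_*-s+2m\eps}\|u_1\|_{X^{\sigma,b}}\prod_{j\ge2}\|u_j\|_{X^{s,b}} .
\]
This is summable over dyadic $L$ if $2m\eps<s-s_*$.

Pairing $|u|^{2m}u$ with $u$ and using \eqref{eq:compare}, we also find that $\|u\|_{L^{2m+2}(\R\times\Sp^d)}\lesssim\|u\|_{X^{s,b}}$. Both estimates extend by density. The second shows that the extended product is the pointwise one.
\end{proof}

We can now finish the proof of Theorem \ref{thm:main}, given Theorem \ref{thm:multi}. Fix $b\in(\frac12,1-b')$, put $\vartheta=1-b-b'>0$, and let
\[
\Phi(u)=\chi(t)e^{it\Delta}f\mp i\chi(t/T)\int_0^te^{i(t-t')\Delta}\bigl(|u|^{2m}u\bigr)(t')\,dt' .
\]
By Lemma \ref{lem:duhamel} and Proposition \ref{prop:nonlinear}, for $\sigma\ge s$,
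\begin{align}
\|\Phi(u)\|_{X^{\sigma,b}}&\le C\|f\|_{KN^\sigma}+C_\sigma T^\vartheta\|u\|_{X^{s,b}}^{2m}\|u\|_{X^{\sigma,b}},\label{eq:tame}\\
\|\Phi(u)-\Phi(v)\|_{X^{s,b}}&\le CT^\vartheta\bigl(\|u\|_{X^{s,b}}+\|v\|_{X^{s,b}}\bigr)^{2m}\|u-v\|_{X^{s,b}} .\label{eq:contract}
\end{align}
If $T^\vartheta R^{2m}$ is small, $\Phi$ is a contraction of the ball of radius $2CR$ in $X^{s,b}$. Its fixed point solves \eqref{eq:NLS} on $[-T,T]$. It is Lipschitz in $f$, and it is analytic in $f$ because $\Phi$ is a continuous polynomial in $(f,u)$.

Taking infima over extensions of $u$, $v$ and $u-v$ separately gives \eqref{eq:contract} in the restricted norms. So two solutions in $X_T^{s,b}$ with the same data agree on an interval whose length depends only on their norms. By iteration they agree on $[-T,T]$.

Finally, let $f\in KN^\sigma$. By \eqref{eq:tame}, the Picard iterates are bounded in $X^{\sigma,b}$ if the time is small in terms of $\sigma$ and $\|f\|_{KN^s}$ only. By Fatou's lemma so is their limit. Since $\|u(t)\|_{KN^s}\lesssim R$ for $|t|\le T$, finitely many such steps cover $[-T,T]$.

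\section{Proof of the main theorem II: products of Gaussian beams}

It remains to prove Proposition \ref{prop:kernel}. It is symmetric in the degrees, so we assume $N_j=\ld_{n_j}$ and write $N=N_1$. By \eqref{eq:polygon} we may also assume $N_2\ge N/k$. Constants depend only on $d$ and $k$.

\subsection{Complex rotations}
The integral $K$ should be small unless the beams meet and their momenta nearly sum to zero. We quantify this using invariance under the complexified rotation group. The underlying principle, that invariant vectors concentrate on the zero set of the moment map, is familiar from Guillemin and Sternberg \cite{GS}. We need a version that is uniform when the degrees have very different sizes.

Let $A$ be a real skew-symmetric matrix with $\|A\|\le1$, so that $H=iA$ is Hermitian. For $\zeta=p+iq\in\mathcal V$ put $z=\zeta/\sqrt2$ and
\[
\ell(A,\zeta)=\la Hz,z\ra=Ap\cdot q,\qquad
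v(A,\zeta)=\min_{c\in\R}|(H-c)z| .
\]
These are the mean and standard deviation of $H$ in the state $z$. Define
\[
\rho(\zeta_1,\dots,\zeta_k)=\sup_{\|A\|\le1}\frac{\bigl|\sum_jn_j\,\ell(A,\zeta_j)\bigr|}{1+\sum_jN_j^{1/2}\,v(A,\zeta_j)} .
\]

\begin{lemma}\label{lem:rotation}
We have
\[
|K|\le Ce^{-\rho}\prod_jN_j^{\frac{d-1}4}\int_{\Sp^d}\exp\Bigl(-\tfrac14\sum_jN_jh(x,\zeta_j)^2\Bigr)dx .
\]
\end{lemma}

\begin{proof}
The function $K$ extends to a polynomial on $(\mathbb C^{d+1})^k$. It is unchanged when $e^{\tau A}$ is applied to all the $\zeta_j$, for real $\tau$ and hence for complex $\tau$. Take $\tau=it$ with $t\in[-1,1]$. The matrix $e^{tH}$ is complex orthogonal, so it preserves the cone $\zeta\cdot\zeta=0$. Therefore $e^{tH}\zeta_j=r_j(t)\zeta_j(t)$ with $r_j(t)>0$ and $\zeta_j(t)\in\mathcal V$, and
\begin{equation}\label{eq:rotate}
K(\zeta_1,\dots,\zeta_k)=\prod_jr_j(t)^{n_j}\;K(\zeta_1(t),\dots,\zeta_k(t)).
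\end{equation}
Write $\ell_j(t)$ and $v_j(t)$ for $\ell$ and $v$ at $(A,\zeta_j(t))$. Differentiation gives
\[
(\log r_j)'=\ell_j,\qquad(\log r_j)''=2v_j^2,\qquad|\zeta_j'|=\sqrt2\,v_j .
\]
In an eigenbasis of $H$, each coordinate of $\zeta_j(t)$ is at most $e^2$ times the corresponding coordinate of $\zeta_j$ in modulus. Hence $v_j(t)\le e^2v_j(0)$, and
\[
|\log r_j(t)-t\ell_j(0)|\le Ct^2v_j(0)^2,\qquad|\zeta_j(t)-\zeta_j|\le C|t|\,v_j(0).
\]

Choose $|t|=(1+\sum N_j^{1/2}v_j(0))^{-1}$, with sign opposite to that of $\sum n_j\ell_j(0)$. Then the product in \eqref{eq:rotate} is at most $C\exp(-|t\sum n_j\ell_j(0)|)$, and $|\zeta_j(t)-\zeta_j|\le CN_j^{-1/2}$. Since $h$ is Lipschitz in $\zeta$, we have
\[
N_jh(x,\zeta_j(t))^2\ge\tfrac12N_jh(x,\zeta_j)^2-C .
\]
Bound the last factor of \eqref{eq:rotate} by \eqref{eq:beam}, and optimize in $A$.
\end{proof}

Now fix $x\in\Sp^d$. For almost every $\zeta$ there is a unique unimodular multiple $p+iq$ of $\zeta$ with $q\perp x$ and $p\cdot x>0$. Passing to it does not change $h$, $\ell$ or $v$. We call $\alpha=q$ the direction of $\zeta$ at $x$, and identify $x^\perp$ with $\R^d$. By invariance under the rotations fixing $x$, the direction is uniformly distributed on $\Sp^{d-1}$ and independent of $h$. Also $p\cdot x=\sqrt{1-h^2}$, so $|p-x|\le\sqrt2\,h$.

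For a unit vector $a\perp x$, take $Ay=(x\cdot y)a-(a\cdot y)x$. Then
\[
H(x+i\alpha)=(a\cdot\alpha)(x+i\alpha)+i\bigl(a-(a\cdot\alpha)\alpha\bigr).
\]
Consequently
\[
\ell(A,\zeta)=\sqrt{1-h^2}\;a\cdot\alpha,\qquad v(A,\zeta)\le|a\wedge\alpha|+2h .
\]
Let $\alpha_j$ be the direction of $\zeta_j$, let $h_j=h(x,\zeta_j)$, and put $\xi=\sum_jN_j\alpha_j$. For $R\ge1$ let $\mathcal R(R)$ be the set of $(\alpha_1,\dots,\alpha_k)\in(\Sp^{d-1})^k$ such that
\begin{equation}\label{eq:resonant}
|a\cdot\xi|\le R\Bigl(1+\sum_jN_j^{1/2}|a\wedge\alpha_j|\Bigr)\qquad\text{for all }a\in\Sp^{d-1}.
\end{equation}
Since $n_j\sqrt{1-h_j^2}=N_j+O(1+N_jh_j^2)$, we have the implication
\begin{equation}\label{eq:implies}
\rho\le R,\quad\max_jN_jh_j^2\le R\quad\Longrightarrow\quad(\alpha_1,\dots,\alpha_k)\in\mathcal R(CR^2).
\end{equation}

\subsection{The measure of the resonant set}
Below, $|\cdot|$ denotes normalized measure when applied to sets of directions.

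\begin{lemma}\label{lem:measure}
For $R\ge1$ we have $|\mathcal R(R)|\le CR^{d+1}N^{-\frac{d-1}2}N_3^{-\frac12}$.
\end{lemma}

\begin{proof}
Put
\[
V=\sum_{j\ge2}N_j\alpha_j,\qquad F=|V|^2-N^2,\qquad\beta=\max_{j\ge2}N_j^{1/2}|\alpha_1\wedge\alpha_j| .
\]
Note that $V$ and $F$ do not depend on $\alpha_1$. On $\mathcal R(R)$ we have $|\xi|\le(k+1)RN^{1/2}$. As $\xi=N\alpha_1+V$, it follows that
\begin{equation}\label{eq:first}
\text{given }\alpha_2,\dots,\alpha_k,\text{ the admissible }\alpha_1\text{ have measure }\lesssim(RN^{-1/2})^{d-1}.
\end{equation}
Moreover $F=|\xi|^2-2N\alpha_1\cdot\xi$. So \eqref{eq:resonant} with $a=\alpha_1$ gives
\begin{equation}\label{eq:F}
|F|\lesssim RN(R+\beta).
\end{equation}
We shall also use that, uniformly in $y\in\R^d$,
\begin{equation}\label{eq:negative}
\int_{\Sp^{d-1}}|N_2\alpha_2+y|^{-r}d\alpha_2\le C_rN^{-r},\qquad0<r<d-1 .
\end{equation}
This holds because $|N_2\alpha_2+y|\ge N_2|\alpha_2\wedge y'|$, where $y'$ is a unit vector parallel to $y$.

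\smallskip
\emph{The case $d\ge3$.} Taking the wedge product of $\xi$ with $\alpha_1$ gives $N_2|\alpha_1\wedge\alpha_2|\le|\xi|+kN_3$. Hence $\beta\lesssim R+N_3^{1/2}$, and $|F|\lesssim R^2NN_3^{1/2}$ by \eqref{eq:F}. With $w=V-N_3\alpha_3$ we have
\[
F=|w|^2+N_3^2-N^2+2N_3\,w\cdot\alpha_3 .
\]
For $d\ge3$ a coordinate of $\alpha_3$ has bounded density. So for fixed $w$ the admissible $\alpha_3$ have measure $\lesssim R^2NN_3^{-1/2}|w|^{-1}$. The lemma now follows from \eqref{eq:negative} with $r=1$ and \eqref{eq:first}.

\smallskip
\emph{The case $d=2$.} The set where $\beta\le2(k+1)R$ has measure $\lesssim R^2(N_2N_3)^{-1/2}$, which is acceptable. On the rest of $\mathcal R(R)$, let $j$ be an index at which $\beta$ is attained, and write $\alpha_j=(\cos\theta_j,\sin\theta_j)$. Then
\[
|\partial_{\theta_j}F|=2N_j|V\wedge\alpha_j|\ge2N_j\bigl(N\beta N_j^{-1/2}-|\xi|\bigr)\ge N\beta N_j^{1/2}.
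\]
Together with \eqref{eq:F} this gives
\begin{equation}\label{eq:logder}
|F|\le\eta\,|\partial_{\theta_j}F|\ne0,\qquad\eta=CRN_j^{-1/2}.
\end{equation}
By \eqref{eq:first}, it suffices to show that for each $j\ge2$ the set of $(\alpha_2,\dots,\alpha_k)$ satisfying \eqref{eq:logder} has measure $\lesssim R^2N_3^{-1/2}$.

Fix all directions but $\alpha_j$. Put $w=V-N_j\alpha_j$, and let $\theta$ be the angle from $w$ to $\alpha_j$. Then
\[
F=F_0+F_1\cos\theta,\qquad F_0=|w|^2+N_j^2-N^2,\qquad F_1=2N_j|w|>0 .
\]
The function $g=F/(F_1\sin\theta)$ takes each value at most twice, and $g'=-1-g\cot\theta$. Where $|g|\le\eta$ and $|\sin\theta|\ge2\eta$ we have $|g'|\ge\frac12$. So the $\theta$ satisfying \eqref{eq:logder} have measure $O(\eta)$. This settles $j=2$ and $j=3$.

If $j\ge4$, we note that \eqref{eq:logder} also forces $|F_0|\le(1+\eta)F_1$. Hence
\[
\bigl||w|^2-N^2\bigr|\lesssim RN_jN ,
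\]
a condition which does not involve $\alpha_j$. Write $w=w'+N_3\alpha_3$. The condition confines the cosine of the angle between $w'$ and $\alpha_3$ to an interval of length $\lesssim RN_jN/(N_3|w'|)$. It therefore confines $\alpha_3$ to a set whose measure is at most a constant times the square root of this length. By \eqref{eq:negative} with $r=\frac12$, the condition holds on a set of measure $\lesssim(RN_j/N_3)^{1/2}$. Multiplying by $\eta$ gives $O(R^{3/2}N_3^{-1/2})$, as required.
\end{proof}

\subsection{Proof of Proposition \ref{prop:kernel}}
Fix $x$, and decompose $\mathcal V^k$ according to the least integer $R\ge1$ with $\rho\le R$ and $\max_jN_jh_j^2\le R$. The $h_j$ and $\alpha_j$ are independent. So \eqref{eq:hlaw}, \eqref{eq:implies} and Lemma \ref{lem:measure} give
\begin{align*}
\int_{\mathcal V^k}e^{-\rho-\frac14\sum N_jh_j^2}
&\lesssim\sum_{R\ge1}e^{-R/4}\prod_j\Bigl(\frac R{N_j}\Bigr)^{\frac{d-1}2}\,|\mathcal R(CR^2)|\\
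&\lesssim N^{-\frac{d-1}2}N_3^{-\frac12}\prod_jN_j^{-\frac{d-1}2}.
\end{align*}
Integrate in $x$, and use Lemma \ref{lem:rotation} and $D_{n_j}\approx N_j^{d-1}$. We obtain
\[
\prod_jD_{n_j}^{1/2}\int_{\mathcal V^k}|K|\lesssim N^{-\frac{d-1}2}N_3^{-\frac12}\prod_{j=1}^kN_j^{\frac{d-1}4}\le N_3^{-\frac12}(N_3\cdots N_k)^{\frac{d-1}4}.
\]
This proves Proposition \ref{prop:kernel}, and with it Theorems \ref{thm:multi} and \ref{thm:main}. \qed

\begin{remark}
Theorem \ref{thm:main} is local in time, and the conserved quantities do not control the $KN^s$ norm. It does not cover $s=s_*$ or the support of the Gibbs measure on $\Sp^2$, and we have shown that $s_*$ is optimal only for $m=1$. It would be interesting to extend Theorem \ref{thm:multi} to spectral clusters on Zoll manifolds, where a substitute for the complex rotations of Lemma \ref{lem:rotation} is needed.
\end{remark}

\end{document}
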